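\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\II}{II}
\def\C{{\mathbb C}}
\def\N{{\mathbb N}}
\def\Z{{\mathbb Z}}
\def\F{{\mathbb F}}
\def\eps{\varepsilon}

\begin{document}

\title{The classification problem for spectra\\ of simple C$^*$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct continuum many simple separable C$^*$-algebras whose spectra are pairwise incomparable under Borel reducibility. This is a strong negative answer to Dixmier's problem. For profinite actions of cocompact lattices in $\Sp(n,1)$, the Borel complexity of the spectrum of the reduced crossed product determines the C$^*$-algebra up to matrix amplification, and is a complete invariant of the associated $\II_1$ factor up to stable isomorphism. We also prove that Borel isomorphism of spectra is not below a Polish group action.
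\end{abstract}

\section{Introduction}

Sasyk and T\"ornquist \cite{ST} combined Borel reducibility with rigidity for the group measure space construction to show that factors cannot be classified by countable structures. We apply the same two tools to a companion problem, the classification of the irreducible representations of a C$^*$-algebra. The difficulty of this problem turns out to be a very fine invariant. It can even recover a $\II_1$ factor from a weakly dense subalgebra.

Let $E$ and $F$ be equivalence relations on standard Borel spaces. A \emph{homomorphism} from $E$ to $F$ is a Borel map sending equivalent points to equivalent points. It is a \emph{reduction} if it also sends inequivalent points to inequivalent points, and $E\leq_B F$ means that a reduction exists. For a separable C$^*$-algebra $A$, let $\approx_A$ be unitary equivalence of pure states. Its quotient is the \emph{spectrum} of $A$. As in \cite{Th}, two spectra are \emph{Borel isomorphic} if there is a bijection between them which, together with its inverse, lifts to a Borel map on pure states. We do not consider isomorphisms without liftings.

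By Glimm's theorem \cite{Gl}, $\approx_A$ is smooth exactly when $A$ is of type I. In 1967 Dixmier asked whether all simple separable C$^*$-algebras with non-smooth spectrum have the same Borel structure on their spectra (see \cite{El,Fa}). Elliott \cite{El} proved this for AF algebras, and the unitary duals of countable amenable groups that are not of type I are likewise all isomorphic \cite{Th}. Kerr, Li and Pichot \cite{KLP} and Farah \cite{Fa} showed that a non-smooth $\approx_A$ is never classifiable by countable structures. Hjorth and T\"ornquist \cite{HT} gave upper bounds for conjugacy of representations. Thus turbulence, the obstruction used in \cite{ST}, is present in every non-smooth spectrum and cannot tell two of them apart. Our first theorem is an analogue for spectra of the theorem of Adams and Kechris \cite{AK} on countable Borel equivalence relations.

\begin{thm}\label{T1}
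There are simple, unital, separable, exact C$^*$-algebras $A_\alpha$, $\alpha\in2^\N$, each with a unique tracial state, such that ${\approx_{A_\alpha}}\not\leq_B{\approx_{A_\beta}}$ whenever $\alpha\neq\beta$. There are also continuum many countable groups whose reduced C$^*$-algebras have pairwise incomparable spectra.
\end{thm}

By a \emph{completion} we mean a pair $(\Gamma,K)$, where $\Gamma$ is a countably infinite dense subgroup of a metrizable profinite group $K$. Let $E(\Gamma,K)$ be the orbit equivalence relation of left translation. Using Haar measure, put
\[
A(\Gamma,K)=C(K)\rtimes_r\Gamma,\qquad M(\Gamma,K)=L^\infty(K)\rtimes\Gamma .
\]
The action is free, minimal and uniquely ergodic. So $A(\Gamma,K)$ is simple and has a unique tracial state, in whose GNS representation it generates the $\II_1$ factor $M(\Gamma,K)$.

\begin{thm}\label{T2}
Let $(\Gamma,K)$ and $(\Gamma',K')$ be completions of torsion-free cocompact lattices in $\Sp(n,1)$ and $\Sp(n',1)$, where $n,n'\geq2$. Put $A=A(\Gamma,K)$ and $A'=A(\Gamma',K')$. The following are equivalent.
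\begin{enumerate}
\item[(i)] $\approx_A$ and $\approx_{A'}$ are Borel reducible to each other.
\item[(ii)] The spectra of $A$ and $A'$ are Borel isomorphic.
\item[(iii)] There are open subgroups $K_0\leq K$, $K_0'\leq K'$ and a topological isomorphism $K_0\to K_0'$ carrying $\Gamma\cap K_0$ onto $\Gamma'\cap K_0'$.
\item[(iv)] $M_k(A)\simeq M_{k'}(A')$ for some $k,k'\geq1$.
\item[(v)] The factors $M(\Gamma,K)$ and $M(\Gamma',K')$ are stably isomorphic.
\end{enumerate}
\end{thm}

Both theorems come from a superrigidity theorem. A \emph{profinite $\Gamma$-space} is an inverse limit $X$ of a sequence of finite $\Gamma$-sets. For $x\in X$, the \emph{point representation} $\pi_x$ of $C(X)\rtimes_r\Gamma$ acts on $\ell^2(\Gamma)$ by
\[
\pi_x(f)\delta_g=f(gx)\delta_g,\qquad \pi_x(u_h)\delta_g=\delta_{hg}.
\]
Call $x$ \emph{free} if its stabilizer is trivial. At free points these representations are irreducible, and they are equivalent precisely when the points are in the same orbit. A homomorphism from $E(\Lambda,K)$ is \emph{trivial} if it maps a conull set into one class.

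\begin{thm}\label{T3}
Let $\Gamma$ be an infinite torsion-free hyperbolic group, $X$ a profinite $\Gamma$-space, and $A=C(X)\rtimes_r\Gamma$. Let $(\Lambda,K)$ be a completion of a group with property (T), and let $y\mapsto\varphi_y$ be a non-trivial homomorphism from $E(\Lambda,K)$ to $\approx_A$. Then there is a Borel map $f:K\to X$ such that, for almost every $y$, the point $f(y)$ is free and the GNS representation of $\varphi_y$ is equivalent to $\pi_{f(y)}$.
\end{thm}

So property (T) singles out the point representations among all irreducible representations. Rigidity for profinite actions, due to Ioana \cite{Io1,Io2}, can then be applied. Taking $X$ to be a point shows that the reduced dual of $\F_2$ is strictly simpler than its full unitary dual. The corresponding statement for nuclear algebras is easier (see the end of \S2). It already answers the qualitative form of Dixmier's question, and we claim no priority for it. To our knowledge, incomparable spectra of simple algebras were not known before.

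The proof of Theorem \ref{T3} is modelled on Ozawa's solidity argument \cite{Oz1}, and on the use of weak amenability and compactness in the uniqueness theorems for Cartan subalgebras \cite{OP,CS,PV}. Those theorems do not apply here. The direct integral of the given representations need not be semifinite, and $L^\infty(K)$ need not be the range of a normal conditional expectation on its commutant. We deal with this by moving a tensor norm estimate from the commutant into $A$, and then using Pisier's row--column decomposition \cite{Pi}.

Isomorphism of factors is reducible to the orbit equivalence relation of a Polish group action \cite[\S5]{ST}. Isomorphism of spectra has no such upper bound. Recall that $E_1$ is eventual equality on $(2^\N)^\N$.

\begin{cor}\label{C4}
There is a Borel family $(B_z)_{z\in(2^\N)^\N}$ of separable unital C$^*$-algebras such that $B_z$ and $B_{z'}$ have Borel isomorphic spectra if and only if $zE_1z'$. Hence Borel isomorphism of spectra is not below a Polish group action. In particular, it is not classifiable by countable structures.
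\end{cor}

Finally, the factors generated by a C$^*$-algebra can be harder to classify than its irreducible representations. Let $\widehat\F_2$ be the profinite completion of $\F_2$.

\begin{cor}\label{C5}
For $A=A(\F_2,\widehat\F_2)$, quasi-equivalence of factor states of type $\II_\infty$ is not Borel reducible to $\approx_A$.
\end{cor}

\section{The exact case}

In this section the only assumption on the target algebra is exactness.

\paragraph{Tensor norms.} Norms of tensors are minimal norms, and $\bar A$ is the conjugate of $A$. For $a_1,\dots,a_n\in\mathcal B(H)$, the number $\|\sum a_i\otimes\bar a_i\|$ is the norm of $Z\mapsto\sum a_iZa_i^*$ on the Hilbert--Schmidt operators. It is preserved by $*$-anti-isomorphisms and does not increase under complete contractions. We shall use Haagerup's inequality \cite[Lemma 2.4]{Ha}:
\begin{equation}\label{CS}
\Big\|\sum b_i\otimes\bar a_i\Big\|^2\leq\Big\|\sum b_i\otimes\bar b_i\Big\|\,\Big\|\sum a_i\otimes\bar a_i\Big\|.
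\end{equation}

\paragraph{Local reflexivity.} If $A$ is exact, then the inclusion of any finite-dimensional operator system into $A^{**}$ is a point-weak$^*$ limit of completely positive contractions into $A$. This is Kirchberg's theorem \cite[Corollary 9.4.1]{BO}.

\begin{lem}\label{transfer}
Let $Q\subseteq\mathcal B(H)$ be a von Neumann algebra, $\eta\in H$ a unit vector, and $\omega$ its vector state on $Q$. For unitaries $v_1,\dots,v_n\in Q$ there are contractions $w_1,\dots,w_n\in Q'$ with
\[
\Big\|\sum w_i\otimes\bar w_i\Big\|\leq\Big\|\sum v_i\otimes\bar v_i\Big\|,\qquad
\|w_i\eta-v_i\eta\|^2\leq\|\omega(v_i^*\cdot v_i)-\omega\|.
\]
\end{lem}

\begin{proof}
Let $\omega^{1/2}$ be the positive vector representing $\omega$ in the standard form $L^2(Q)$. Define a partial isometry $W:H\to L^2(Q)$ by $W(x\eta)=x\omega^{1/2}$ for $x\in Q$, and $W=0$ on $(Q\eta)^\perp$. It intertwines the left actions of $Q$. Let $R_i$ be right multiplication by $v_i$, and put $w_i=W^*R_iW\in Q'$. The first inequality follows because $w_i$ is a compression of $R_i$. Also
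\[
w_i\eta-v_i\eta=W^*(\omega^{1/2}v_i-v_i\omega^{1/2}),
\]
so the second follows from the Araki--Powers--St\o rmer inequality.
\end{proof}

Let $A$ be unital, separable and exact. Let $(\Lambda,K)$ be a completion of a property (T) group, and let $y\mapsto\varphi_y$ be a non-trivial homomorphism from $E(\Lambda,K)$ to $\approx_A$. The GNS triples $(H_y,\sigma_y,\xi_y)$ form a measurable field. We write $(H,\sigma,\xi)$ for its direct integral over Haar measure. Matrix algebras over $A$ act through amplifications of these representations.

\begin{prop}\label{extract}
For every $0<\eps<1$ there are $d,n\geq1$, elements $\lambda_1,\dots,\lambda_n\in\Lambda$, contractions $a_1,\dots,a_n\in M_d(A)$, and measurable fields of unit vectors $\eta_y,\eta^1_y,\dots,\eta^n_y\in\C^d\otimes H_y$ such that:
\begin{enumerate}
\item[(a)] $\|\sum a_i\otimes\bar a_i\|\leq\eps^2n$;
\item[(b)] $\eta_y\in\C^d\otimes\xi_y$, and $\eta_y^i$ defines the same state on $M_d(A)$ as $\eta_{\lambda_iy}$;
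\item[(c)] $\|a_i\eta-\eta^i\|\leq\eps$ in $\C^d\otimes H$, for every $i$.
\end{enumerate}
\end{prop}

\begin{proof}
Put $N=\sigma(A)''$. By Kadison transitivity and measurable selection, there are measurable maps $y\mapsto u(\lambda,y)\in\mathcal U(A)$ with
\[
\varphi_{\lambda y}=\varphi_y\big(u(\lambda,y)^*\cdot u(\lambda,y)\big)
\]
and $u(1,y)=1$. Define unitary intertwiners $c(\lambda,y):H_{\lambda y}\to H_y$ by
\[
c(\lambda,y)\sigma_{\lambda y}(a)\xi_{\lambda y}=\sigma_y(au(\lambda,y))\xi_y .
\]
Then $(v_\lambda\zeta)_y=c(\lambda,y)\zeta_{\lambda y}$ defines unitaries $v_\lambda\in N'$. Let $S\ni1$ be a finite Kazhdan set for $\Lambda$.

\medskip\noindent{\bf Claim.} The operator $T=|S|^{-1}\sum_{s\in S}v_s\otimes\bar v_s$ has norm less than $1$.

\medskip\noindent{\it Proof of Claim.} Suppose $\|T\|=1$. Since $v_1=1$, there are Hilbert--Schmidt operators $Z_j$ on $H$ with $\|Z_j\|_2=1$ and $\|v_sZ_jv_s^*-Z_j\|_2\to0$ for $s\in S$.

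Let $\mathcal D=\int^\oplus\mathcal B(H_y)\,dy$, with trace $\int\Tr$. By Schur's lemma, $c$ satisfies the cocycle identity up to scalars. Conjugation by the $v_\lambda$ therefore gives a trace preserving right action of $\Lambda$ on $\mathcal D$. The normal states $\Tr(Z_j^*\cdot Z_j)|_{\mathcal D}$ are asymptotically $S$-invariant in norm. So the square roots of their densities are asymptotically $S$-invariant in $L^2(\mathcal D)$.

Property (T) gives a non-zero invariant vector $(Z_y)_y\in L^2(\mathcal D)$. The positive functional $a\mapsto\Tr(Z_y^*\sigma_y(a)Z_y)$ is then a $\Lambda$-invariant function of $y$. By ergodicity it is almost everywhere equal to one non-zero functional. Its GNS representation is a multiple of $\sigma_y$ for almost every $y$, so the homomorphism is trivial. This proves the Claim.

\medskip
Expanding a high power of $T$ gives unitaries $V_1,\dots,V_n\in N'$, each a product of some $v_s$, such that
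\[
\Big\|\sum V_i\otimes\bar V_i\Big\|\leq\eps^2n .
\]
There are $\lambda_i\in\Lambda$ and unitary intertwiners $c_i(y)$ with $(V_i\zeta)_y=c_i(y)\zeta_{\lambda_iy}$. There are also measurable maps $u_i:K\to\mathcal U(A)$ with $(V_i\xi)_y=\sigma_y(u_i(y))\xi_y$.

Put $\gamma=\eps^2/8$. Since $K$ is profinite, we can choose an open normal subgroup $L$ and unitaries $u_{i,t}\in A$, $t\in K/L$, with
\[
\int\|u_i(y)-u_{i,yL}\|^2\,dy\leq\gamma^2 .
\]
Let $p_t\in N'$ be multiplication by the indicator function of $t$. Put $d=[K:L]$ and
\[
\eta=\sum_t\delta_t\otimes p_t\xi\in\C^d\otimes H,
\]
and let $\omega$ be the vector state of $\eta$ on $1\otimes N'$. The two unit vectors
\[
\sum_t\delta_t\otimes p_tV_i\xi,\qquad \sum_t\delta_t\otimes\sigma(u_{i,t})p_t\xi
\]
are at distance at most $\gamma$. Since $p_tV_i=V_ip_{\lambda_it}$, the first defines the state $\omega(V_i^*\cdot V_i)$ on $N'$. The second defines $\omega$. Hence
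\begin{equation}\label{almost}
\|\omega(V_i^*\cdot V_i)-\omega\|\leq2\gamma .
\end{equation}

Put $\eta^i=(1\otimes V_i)\eta$. Then (b) holds. Lemma \ref{transfer}, applied to $Q=1\otimes N'$, gives contractions $w_i\in M_d(N)$ with
\[
\Big\|\sum w_i\otimes\bar w_i\Big\|\leq\eps^2n,\qquad\|w_i\eta-\eta^i\|\leq\eps/2 .
\]
Now $M_d(N)$ is a direct summand of $M_d(A)^{**}$. By local reflexivity, followed by taking convex combinations, there is a complete contraction $\theta$ from the span of the $w_i$ into $M_d(A)$ such that $\|\theta(w_i)\eta-w_i\eta\|\leq\eps/2$ for all $i$. The elements $a_i=\theta(w_i)$ satisfy (a) and (c).
\end{proof}

\noindent{\it Remark.} If $A$ is nuclear, then $N'$ is semidiscrete, and \eqref{almost} gives
\[
\Big\|\sum V_i\otimes\bar V_i\Big\|\geq\operatorname{Re}\sum\langle V_i\omega^{1/2}V_i^*,\omega^{1/2}\rangle\geq(1-\gamma)n .
\]
This is impossible for small $\eps$. So every homomorphism from $E(\Lambda,K)$ to the spectrum of a nuclear algebra is trivial. On the other hand, point representations reduce $E(\Lambda,K)$ to the spectrum of $A(\Lambda,K)$, and hence to that of $C^*(\F_\infty)$.

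\section{The hyperbolic case}

We now prove Theorem \ref{T3}. Fix $\Gamma$, $X=\varprojlim X_j$ and $A$ as in its statement. The action factors through a compact group, so there is an invariant probability measure $\nu$ on $X$ with full support. Let $M=L^\infty(X,\nu)\rtimes\Gamma$, with its trace. Then $A\subseteq M$ and
\[
L^2(M)=\bigoplus_{g\in\Gamma}L^2(X)u_g .
\]
For a finite set $F\subseteq\Gamma$, let $P_F$ be the projection onto the summands indexed by $F$. We use the same symbol for its amplifications. We regard $A$ as acting on $L^2(M)$ from the left.

\paragraph{Two properties of hyperbolic groups.} First, the left--right action of $\Gamma\times\Gamma$ on $\beta\Gamma\setminus\Gamma$ is amenable, and $\Gamma$ is exact \cite[\S5.3]{BO}. In particular $A$ is exact.

Second, $\Gamma$ is weakly amenable \cite{Oz2}. That is, there are finitely supported Herz--Schur multipliers that converge pointwise to $1$ and have norms bounded by a constant $C$. They act on $M$ with the same completely bounded norms. Composing them with the trace preserving conditional expectations onto $\ell^\infty(X_j)\rtimes\Gamma$, we obtain maps
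\begin{equation}\label{wa}
\Theta_k:M\to A,\qquad\|\Theta_k\|_{cb}\leq C,\qquad\|\Theta_k(a)-a\|\to0\quad(a\in A).
\end{equation}

The first lemma is the familiar Akemann--Ostrand estimate, with coefficients. Write $\rho(a\otimes\bar b)\zeta=a\zeta b^*$ for $\zeta\in L^2(M)$.

\begin{lem}\label{AO}
Let $D$ be a unital C$^*$-algebra of operators, and let $z$ belong to the algebraic tensor product of $A$, $\bar A$ and $D$. Then
\[
\inf_F\|(\rho\otimes\mathrm{id})(z)(1-P_F)\|\leq\|z\| .
\]
\end{lem}

\begin{proof}
We may assume that $z$ is supported on finitely many elements of $\Gamma\times\Gamma$. The left and right actions of $C(X)$, the diagonal action of $\ell^\infty(\Gamma)$, and $D$ commute with one another. Together with left and right translations they give a representation of the full crossed product
\[
\big(C(X\times X)\otimes\ell^\infty(\Gamma)\otimes D\big)\rtimes(\Gamma\times\Gamma).
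\]
The indicator functions $1_F$ form an approximate unit for the ideal generated by $c_0(\Gamma)$. So the infimum is at most the norm of $z$ in the quotient by this ideal. That quotient is the full crossed product with $C(\beta\Gamma\setminus\Gamma)$ in place of $\ell^\infty(\Gamma)$. By amenability of the action it is also the reduced one \cite[Theorem 4.3.4]{BO}. It therefore contains
\[
(C(X\times X)\otimes D)\rtimes_r(\Gamma\times\Gamma)=A\otimes\bar A\otimes D
\]
isometrically.
\end{proof}

The next lemma distinguishes the point representations from all the others.

\begin{lem}\label{cutoff}
Let $\varphi$ be a pure state of $A$ whose GNS representation is not equivalent to $\pi_x$ for any free $x$. For every finite $F\subseteq\Gamma$ and all $\eps,\gamma>0$ there is $e\in A$ with
\[
0\leq e\leq1,\qquad\|P_Fe\|\leq\eps,\qquad\varphi(1-e)<\gamma .
\]
\end{lem}

\begin{proof}
Let $\mathcal B$ be the C$^*$-algebra generated by $A$ and the projections $P_{\{g\}}$. We first show that every state of $\mathcal B$ extending $\varphi$ vanishes at $P_F$.

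Suppose that one does not, and work in its GNS representation. The projections $P_{\{g\}}$ commute with $C(X)$ and are translated by the unitaries $u_h$. So their ranges span a subspace on which $A$ acts by a representation induced from $C(X)$. The component of the cyclic vector in this subspace defines a non-zero positive functional dominated by $\varphi$, hence a multiple of $\varphi$. Disintegrating the representation of $C(X)$, we get
\[
\varphi=\int\chi_x\,d\mu(x),
\]
where $\chi_x$ is a positive functional that is normal for $\pi_x$. By purity, almost every $\chi_x$ is a multiple of $\varphi$. Thus the GNS representation of $\varphi$ is contained in some $\pi_x$.

The commutant of $\pi_x$ is the group von Neumann algebra of the stabilizer of $x$. It has a minimal projection only if the stabilizer is finite. Since $\Gamma$ is torsion-free, $x$ is free, contrary to our assumption.

By the Hahn--Banach theorem it follows that
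\[
\inf\{\varphi(b):b\in A,\ b\geq P_F\}=0 .
\]
Choose such a $b$ with $\varphi(b)<\eps^2\gamma$, and put $e=(1+\eps^{-2}b)^{-1}$. Then $eP_Fe\leq ebe\leq\eps^2$ and $1-e\leq\eps^{-2}b$.
\end{proof}

The following decomposition goes back to Pisier \cite{Pi}. We include a proof of the form we need.

\begin{lem}\label{RC}
Let $(Q,\tau)$ be a tracial von Neumann algebra and $b_1,\dots,b_n\in Q$. Let $r$ be the norm of $\zeta\mapsto\sum b_i\zeta b_i^*$ on $L^2(Q)$. Then $b_i=b_i'+b_i''$, where $b_i',b_i''\in Q$ and
\[
\Big\|\sum b_i'(b_i')^*\Big\|+\Big\|\sum(b_i'')^*b_i''\Big\|\leq r/2 .
\]
\end{lem}

\begin{proof}
Let $h,k$ range over the positive invertible elements of $Q$ with trace $1$. Let $\zeta=(\zeta_i)$ range over the weakly compact convex subset of $L^2(Q)^n$ defined by $\|\zeta_i\|_2\leq\|b_i\|_2$. The function
\[
\Phi(\zeta;h,k)=\sum_i\big(\|h^{1/2}\zeta_i\|_2^2+\|(b_i-\zeta_i)k^{1/2}\|_2^2\big)
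\]
is convex and weakly lower semicontinuous in $\zeta$, and affine in $(h,k)$.

Let $L_h$ and $R_k$ denote left and right multiplication. For fixed $h,k$, the choice $\zeta_i=R_k(L_h+R_k)^{-1}b_i$ is admissible and gives
\[
\Phi=\sum\Big\langle\frac{L_hR_k}{L_h+R_k}b_i,b_i\Big\rangle
\leq\frac12\sum\langle h^{1/2}b_ik^{1/2},b_i\rangle
=\frac12\sum\langle b_ik^{1/2}b_i^*,h^{1/2}\rangle\leq\frac r2 .
\]
By the minimax theorem, a single $\zeta$ satisfies $\Phi(\zeta;h,k)\leq r/2$ for all $h,k$. Taking the supremum over $h,k$ shows that $b_i'=\zeta_i$ and $b_i''=b_i-\zeta_i$ are bounded and satisfy the inequality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
The relation $\approx_A$ is Borel. Hence the set of pairs $(y,x)$ with $x$ free and $\sigma_y\simeq\pi_x$ is Borel, and its sections over $K$ are countable. By the Lusin--Novikov theorem its projection to $K$ is Borel and admits a Borel selection. This projection is $\Lambda$-invariant. If it is conull we are done. So suppose it is null.

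Choose $0<\eps<1$ so small that
\begin{equation}\label{small}
1-4\eps>2C\sqrt{2\eps},
\end{equation}
and apply Proposition \ref{extract}.

\medskip\noindent{\it Cutting off a finite part of $\Gamma$.}
For an open normal subgroup $L\leq K$, let $\kappa_L$ be the permutation representation of $\Lambda$ on $\ell^2(K/L)$. Put $\kappa=\bigoplus_L\kappa_L\otimes\bar\kappa_L$. By (a) and \eqref{CS},
\[
\Big\|\sum\kappa(\lambda_i)\otimes a_i\otimes\bar a_i\Big\|\leq\eps n .
\]
Let $T$ be the corresponding operator in which $a_i\otimes\bar a_i$ acts on $L^2(M_d(M))$ by $\zeta\mapsto a_i\zeta a_i^*$. Then $\|T\|\leq n$. Lemma \ref{AO}, with the matrix factors absorbed into $D$, gives a finite set $F\subseteq\Gamma$ such that
\[
\|T(1-P_F)\|\leq2\eps n .
\]

Lemma \ref{cutoff} applies to almost every $\varphi_y$. Since $A$ is separable, the resulting elements can be chosen from a countable set and measurably in $y$. Approximating this choice by a locally constant one, we obtain an open normal subgroup $L$ and positive contractions $e_t\in A$, $t\in K/L$, with
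\[
\|P_Fe_t\|\leq\eps,\qquad\int\|\sigma_y(1-e_{yL})\xi_y\|^2\,dy\leq\eps^2 .
\]
Put
\[
\widetilde A=\mathcal B(\ell^2(K/L))\otimes M_d(A)\ \subseteq\
\widetilde M=\mathcal B(\ell^2(K/L))\otimes M_d(M).
\]
Let $e\in\widetilde A$ be the diagonal matrix with entries $1\otimes e_t$, and define
\[
\tilde a_i=\kappa_L(\lambda_i)\otimes a_i,\qquad b_i=e\tilde a_ie .
\]
The operator $\zeta\mapsto\sum\tilde a_i\zeta\tilde a_i^*$ on $L^2(\widetilde M)$ is a direct summand of $T$. Moreover $\|P_F(e\zeta e)\|_2\leq\eps\|\zeta\|_2$. Consequently
\[
\Big\|\sum b_i\zeta b_i^*\Big\|_2\leq\|T(e\zeta e)\|_2\leq3\eps n\|\zeta\|_2 .
\]
Apply Lemma \ref{RC} in $\widetilde M$, and then apply one of the maps \eqref{wa} entrywise. This gives $r_i,s_i\in\widetilde A$ such that
\begin{equation}\label{split}
\|b_i-r_i-s_i\|\leq\eps,\qquad
\Big\|\sum r_ir_i^*\Big\|,\ \Big\|\sum s_i^*s_i\Big\|\leq2C^2\eps n .
\end{equation}
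These elements belong to $\widetilde A$, so they act in our original representations.

\medskip\noindent{\it The contradiction.}
Define unit vectors in $\ell^2(K/L)\otimes\C^d\otimes H$ by
\[
\tilde\eta_y=\delta_{yL}\otimes\eta_y,\qquad
\tilde\eta^i_y=\delta_{\lambda_iyL}\otimes\eta^i_y .
\]
By (b), $\tilde\eta^i_y$ and $\tilde\eta_{\lambda_iy}$ define the same state on $\widetilde A$. Since Haar measure is invariant, all the vectors $\tilde\eta,\tilde\eta^1,\dots,\tilde\eta^n$ define one state $\Psi$. In particular
\[
\|e\tilde\eta^i-\tilde\eta^i\|=\|e\tilde\eta-\tilde\eta\|\leq\eps .
\]
By (c) we have $\|\tilde a_i\tilde\eta-\tilde\eta^i\|\leq\eps$. Hence $\|b_i\tilde\eta-\tilde\eta^i\|\leq3\eps$. Now \eqref{split} gives
\begin{align*}
(1-4\eps)n&\leq\operatorname{Re}\sum_i\langle(r_i+s_i)\tilde\eta,\tilde\eta^i\rangle
\leq\sum_i\|r_i^*\tilde\eta^i\|+\sum_i\|s_i\tilde\eta\|\\
&\leq\sqrt n\,\Big(\Psi\Big(\sum r_ir_i^*\Big)^{1/2}+\Psi\Big(\sum s_i^*s_i\Big)^{1/2}\Big)
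\leq2C\sqrt{2\eps}\;n .
\end{align*}
This contradicts \eqref{small}.
\end{proof}

\noindent{\it Remark.} Theorem \ref{T3} also applies to a homomorphism defined only on a conull Borel set: restrict to an invariant conull Borel subset and extend by a constant. A reduction defined on a conull set is non-trivial, because the orbits are null.

\section{Incomparable spectra}

We use Ioana's theorem \cite[Theorem B]{Io1} in the following form. If $(\Lambda,K)$ is a completion of a property (T) group, then every measurable cocycle from $\Lambda\times K$ to a countable group is cohomologous to one that factors through $\Lambda\times K/K_0$, for some open normal subgroup $K_0$.

\begin{lem}\label{cocycle}
Let $(\Lambda,K)$ and $(\Gamma,K')$ be completions, where $\Lambda$ has property (T). Let $K'$ act continuously on a compact metrizable space $X$. Suppose that $f$ reduces the restriction of $E(\Lambda,K)$ to a conull set to the $\Gamma$-orbit equivalence relation on the free points of $X$. Then there are an open subgroup $K_0\leq K$ and a homomorphism $\theta:\Lambda\cap K_0\to\Gamma$ such that the closure $G\leq K_0\times K'$ of the graph of $\theta$ satisfies:
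\begin{enumerate}
\item[(1)] if $(t,t')\in G$ and $t'\in\Gamma$, then $t\in\Lambda$;
\item[(2)] if $K'$ acts freely on $X$, then $G$ is the graph of a continuous homomorphism $K_0\to K'$.
\end{enumerate}
\end{lem}

\begin{proof}
The equation $f(\lambda y)=w(\lambda,y)f(y)$ defines a $\Gamma$-valued cocycle almost everywhere. Ioana's theorem gives $K_0$, $\theta$ and a measurable map $f_0:K_0\to X$ such that, almost everywhere,
\[
f_0(y)\in\Gamma f(y),\qquad f_0(\lambda y)=\theta(\lambda)f_0(y)\quad(\lambda\in\Lambda\cap K_0).
\]
Translation is continuous for convergence in measure. So for each $(t,t')\in G$ we have $f_0(ty)=t'f_0(y)$ almost everywhere.

If $t'\in\Gamma$, then $ty\in\Lambda y$ for almost every $y$, because $f$ is a reduction. This proves (1). If $K'$ acts freely, then $t=1$ forces $t'=1$. As $G$ is compact and projects onto $K_0$, this proves (2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
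Take a cocompact arithmetic lattice in $\Sp(2,1)$. Restricting scalars and passing to a subgroup of finite index, we obtain an infinite torsion-free hyperbolic group $\Gamma\leq\GL_d(\Z)$ with property (T).

Choose primes $d+1<p_0<p_1<\cdots$ such that $p_j>p_{j-1}^d$ and $p_j$ is a primitive root modulo each earlier $p_i$. This is possible by Dirichlet's theorem. For $i\neq j$, the prime $p_i$ does not divide
\[
|\GL_d(\Z/p_j\Z)|=p_j^{d(d-1)/2}\prod_{k=1}^d(p_j^k-1).
\]
For $\alpha\in2^\N$ put $R_\alpha=\prod_i\Z_{p_{2i+\alpha(i)}}$, a product of rings of $p$-adic integers. Let $K_\alpha$ be the closure of $\Gamma$ in $\GL_d(R_\alpha)$, and let $A_\alpha=A(\Gamma,K_\alpha)$.

The additive group $X_\alpha=M_d(R_\alpha)$ is a profinite $\Gamma$-space under left multiplication. Let $G_\alpha$ be the semidirect product of its Pontryagin dual by $\Gamma$. Then $C_r^*(G_\alpha)=C(X_\alpha)\rtimes_r\Gamma$. Since $K_\alpha\subseteq X_\alpha$ is closed and invariant, $A_\alpha$ is a quotient of this algebra. Using point representations we have
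\[
E(\Gamma,K_\alpha)\ \leq_B\ {\approx_{A_\alpha}}\ \leq_B\ {\approx_{C_r^*(G_\alpha)}} .
\]
Both assertions therefore follow from the next Claim.

\medskip\noindent{\bf Claim.} If $\alpha\neq\beta$, then no restriction of $E(\Gamma,K_\alpha)$ to a conull set is Borel reducible to $\approx_{C_r^*(G_\beta)}$.

\medskip\noindent{\it Proof of Claim.} Otherwise Theorem \ref{T3} gives a reduction, on a conull set, to the free part of $X_\beta$. Lemma \ref{cocycle} then gives $G\leq K_0\times K_\beta$, with $K_0$ open in $K_\alpha$.

Choose a prime $p$ that occurs in $R_\alpha$ but not in $R_\beta$. The group $G$ maps onto $K_0$, whose image in $\GL_d(\Z_p)$ is infinite and virtually pro-$p$. Hence a Sylow pro-$p$ subgroup of $G$ is infinite, and so uncountable. By the choice of the primes, $K_\beta$ has no non-trivial pro-$p$ subgroup. Thus the Sylow subgroup lies in $K_0\times\{1\}$. It contains some $(t,1)$ with $t\notin\Gamma$, contradicting Lemma \ref{cocycle}(1).
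\end{proof}

\begin{proof}[Proof of Corollary \ref{C4}]
For $s\in2^j$ put $q_s=\prod_{i<j}p_{2i+s(i)}^{\,j}$. Let $X$ be the inverse limit over $j$ of the disjoint unions, over $s\in2^j$, of the images of $\Gamma$ in $\GL_d(\Z/q_s\Z)$. Then $X$ maps onto $2^\N$, and its fibre over $\alpha$ is $K_\alpha$.

The algebra $\mathcal A=C(X)\rtimes_r\Gamma$ contains $C(2^\N)$ in its centre, so each pure state lies over a point of $2^\N$. For compact $Y\subseteq2^\N$, let $\mathcal A_Y$ be the quotient whose pure states are those lying over $Y$. Exactness of $\Gamma$ gives $\mathcal A_{\{\alpha\}}=A_\alpha$.

Identify $2^\N$ with $(2^\N)^\N$, and put
\[
Y_j(z)=\{z':z'_i=z_i\text{ for all }i\geq j\}.
\]
Let $B_z$ be the unitization of the $c_0$-direct sum of the algebras $\mathcal A_{Y_j(z)}$, $j\in\N$. These are quotients of one separable algebra, and the quotient norms are Borel functions of $z$.

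Apart from one character, a pure state of $B_z$ is a pair $(j,\varphi)$, where $\varphi$ is a pure state of $\mathcal A$ lying over a point of $Y_j(z)$. Each point of the $E_1$-class of $z$ belongs to $Y_j(z)$ for all large $j$. Shifting $j$ by the least such index identifies $\approx_{B_z}$, in a Borel way, with one extra point together with countably many copies of the restriction of $\approx_{\mathcal A}$ to the states over that $E_1$-class. So $zE_1z'$ implies that the spectra are Borel isomorphic.

Conversely, suppose ${\approx_{B_z}}\leq_B{\approx_{B_{z'}}}$. Then $E(\Gamma,K_z)\leq_B{\approx_{B_{z'}}}$. By ergodicity, the image of a conull set lies in a single summand and over a single point $\beta$ with $\beta E_1z'$. The preceding Claim forces $\beta=z$.

Finally, $E_1$ is not reducible to the orbit equivalence relation of any Borel action of a Polish group \cite[Theorem 4.2]{KL}.
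\end{proof}

\section{The spectrum determines the factor}

We first determine exactly when one of our spectra reduces to another.

\begin{prop}\label{criterion}
Let $(\Lambda,K)$ and $(\Gamma,K')$ be completions, where $\Lambda$ has property (T) and $\Gamma$ is torsion-free and hyperbolic. The following are equivalent.
\begin{enumerate}
\item[(a)] ${\approx_{A(\Lambda,K)}}\leq_B{\approx_{A(\Gamma,K')}}$.
\item[(b)] $E(\Lambda,K)\leq_B{\approx_{A(\Gamma,K')}}$.
\item[(c)] The restriction of $E(\Lambda,K)$ to some conull set is Borel reducible to $E(\Gamma,K')$.
\item[(d)] There are an open subgroup $K_0\leq K$ and a continuous injective homomorphism $\theta:K_0\to K'$ with $\theta^{-1}(\Gamma)=\Lambda\cap K_0$.
\end{enumerate}
\end{prop}

\begin{proof}
Point representations give (a)$\Rightarrow$(b), and Theorem \ref{T3} gives (b)$\Rightarrow$(c).

Assume (c). Lemma \ref{cocycle} gives a continuous homomorphism $\theta:K_0\to K'$ with $\theta^{-1}(\Gamma)=\Lambda\cap K_0$. Its kernel is countable and compact, hence finite. Shrinking $K_0$ gives (d).

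Assume (d), and put $\Lambda_0=\Lambda\cap K_0$ and $k=[K:K_0]$. The indicator functions of the left cosets of $K_0$ are equivalent projections with sum $1$. Therefore
\begin{equation}\label{amp}
A(\Lambda,K)\simeq M_k(A(\Lambda_0,K_0)),\qquad M(\Lambda,K)\simeq M_k(M(\Lambda_0,K_0)).
\end{equation}
For any $B$, the spectra of $B$ and $M_k(B)$ are Borel isomorphic. In one direction, compose a state with the first matrix entry. In the other, restrict to the first diagonal corner of positive weight and normalize. So it suffices to reduce the spectrum of $A(\Lambda_0,K_0)$.

Identify $K_0$ with $\theta(K_0)$, so that $\Lambda_0=\Gamma\cap K_0$. Let
\[
\Phi:A(\Gamma,K')\to A(\Lambda_0,K_0)
\]
be the conditional expectation onto $C(K')\rtimes_r\Lambda_0$, followed by restriction to $K_0$. For a pure state $\varphi$, consider the GNS representation of $\varphi\circ\Phi$ on a space $H$, and let $p$ be the spectral projection of $K_0$. The cyclic vector belongs to $pH$, and the sets $gK_0$, $g\in\Gamma/\Lambda_0$, are pairwise disjoint. Hence
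\[
H=\bigoplus_{g\in\Gamma/\Lambda_0}u_gpH,
\]
and $pH$ carries the GNS representation of $\varphi$. Restriction to $pH$ identifies the intertwiners of two such representations with the intertwiners of the original ones. Thus $\varphi\mapsto\varphi\circ\Phi$ preserves purity and is a continuous reduction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
Both lattices are hyperbolic and have property (T). By \eqref{amp}, (iii) implies (iv) and (v). We have just seen that (iv) implies (ii), and (ii) clearly implies (i).

If (i) holds, then condition (d) of Proposition \ref{criterion} holds in both directions. The same is true if (v) holds. Indeed, a free ergodic probability measure preserving action of a non-elementary hyperbolic group gives a factor with a unique Cartan subalgebra up to unitary conjugacy \cite{PV}. So (v) makes the two actions stably orbit equivalent, which gives condition (c) in both directions.

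It remains to deduce (iii) from these two instances of (d). Each lattice has a subgroup of finite index that embeds in the other. The lattices are fundamental groups of closed aspherical manifolds of dimensions $4n$ and $4n'$. Homology with coefficients in $\Z/2\Z$ therefore gives $n=n'$.

A subgroup of infinite index in $\Gamma'$ corresponds to a non-compact cover, and so has zero homology in degree $4n$. Hence $\theta(\Gamma\cap K_0)$ has finite index in $\Gamma'$. Its closure $K_0'=\theta(K_0)$ is then open in $K'$. By (d), $\theta$ carries $\Gamma\cap K_0$ onto $\Gamma'\cap K_0'$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C5}]
Let $\Lambda=\SL(3,\Z)$, with profinite completion $K$. This group has property (T) and is generated by two elements. Choose a surjection $\F_2\to\Lambda$, with kernel $\Delta$, and extend it to $q:\widehat\F_2\to K$. The kernel of $q$ is the closure of $\Delta$.

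For $y\in K$, let $\mu_y$ be the translate of the Haar measure of $\ker q$ that is supported on $q^{-1}(y)$. Let $\varphi_y$ be the composition of $\mu_y$ with the canonical expectation $A\to C(\widehat\F_2)$. The map $y\mapsto\varphi_y$ is continuous. The GNS representation of $\varphi_y$ is induced from $\mu_y$, and is quasi-equivalent to the representation induced from
\[
\tilde\mu_y=\sum_{\lambda\in\Lambda}\mu_{\lambda y}.
\]
This is an infinite, non-atomic, $\F_2$-invariant measure. It is ergodic, because $\Delta$ acts ergodically on each fibre of $q$. The action is free, so $\varphi_y$ generates the $\II_\infty$ factor $L^\infty(\tilde\mu_y)\rtimes\F_2$.

Points in the same $\Lambda$-orbit give the same measure $\tilde\mu_y$, and points in different orbits give mutually singular measures. Thus $y\mapsto\varphi_y$ reduces $E(\Lambda,K)$ to quasi-equivalence of factor states of type $\II_\infty$. If the latter were reducible to $\approx_A$, Proposition \ref{criterion} would embed a subgroup of finite index of $\Lambda$ in $\F_2$. Property (T) rules this out.
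\end{proof}

\noindent{\it Remark.} Profiniteness of the source action was used to obtain \eqref{almost}. We do not know whether Theorem \ref{T3} holds for all ergodic probability measure preserving actions of property (T) groups. We also do not know whether a simple non-nuclear C$^*$-algebra can have the same Borel spectrum as the CAR algebra.

\end{document}
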